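\documentclass{article}
\usepackage{fullpage}
\usepackage{mathtools, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{rrule}{Reduction Rule}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\SC}{\textsc{Steiner Cycle}}
\newcommand{\Thin}{\textsc{Thin}}

\title{Polynomial Kernelization for Steiner Cycle,\\ with and without Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The \SC{} problem, also called $K$-\textsc{Cycle} or $T$-\textsc{Cycle}, asks whether an undirected graph has a cycle through $k$ specified vertices. Wahlstr\"om [STACS 2013] compressed it, in randomized polynomial time, into a matrix problem of size $\Oh(k^3)$. That problem is not known to be in $\mathsf{NP}$, and he asked whether \SC{} also has a polynomial kernel. It has since been the standard candidate for separating the two notions.

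We show that \SC{} has a randomized kernel with $\Oh(k^5)$ vertices and edges on general graphs. The kernel is a topological minor of the input. It is also a boundaried kernel, which answers a question of Antipov and Kratsch. The same algorithm finds a topological minor with $\Oh(k^5)$ edges that exactly preserves all minimum vertex cuts between subsets of $k$ terminals. Consequently, every graph of treewidth $k$ has a topological minor of size polynomial in $k$ and treewidth $\Omega(k)$. This answers a question of Chekuri and Chuzhoy [SODA 2015].
\end{abstract}

\section{Introduction}

Efficient preprocessing with a size guarantee comes in two forms. A polynomial \emph{kernelization} turns an instance into an equivalent instance of the same problem whose size is polynomial in the parameter. A polynomial \emph{compression} may output an instance of any problem. For $\mathsf{NP}$-hard problems the difference rarely matters, because a target problem in $\mathsf{NP}$ can be reduced back to the original one.

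The well-known exception is \SC: given a graph $G$ and a set $K$ of vertices, decide whether some cycle of $G$ contains all of $K$. Wahlstr\"om~\cite{Wah13} gave a randomized compression to $\Oh(|K|^3)$ bits. Its output is a matrix from which the answer is obtained as a sum of exponentially many determinants, and no way back to a small graph was known. He asked for a polynomial kernel, and further for one that works by reduction rules on the graph. Gahlawat, Rathod, and Zehavi~\cite{GRZ25} recently settled the planar case. They point out that \SC{} is the only natural problem with a known polynomial compression but no known polynomial kernel, and they rank the general case among the biggest problems of the field.

The question also arises in local preprocessing. A \emph{boundaried kernelization}~\cite{AK25a} shrinks one part of a graph without seeing the rest, to a size that depends only on the local parameter and on the number of vertices shared with the rest. Antipov and Kratsch~\cite{AK25b} carried the matroid-based kernels of Kratsch and Wahlstr\"om~\cite{KW20} over to this setting. They name \SC{} as a further target, and note that an ordinary kernel would probably have to be found first.

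\subparagraph{Our work.}
We obtain both the ordinary and the boundaried kernel.

\begin{theorem}\label{thm:main}
\SC$[|K|]$ admits a randomized polynomial kernelization with $\Oh(|K|^5)$ vertices and edges. More generally, it admits a randomized polynomial boundaried kernelization with $\Oh((|B|+|K|)^5)$ vertices and edges, where $B$ is the boundary. The output is always a topological minor of the input graph $G$, there are no false positives, and the failure probability is at most $2^{-|V(G)|}$.
\end{theorem}

No restriction on the glued instance is needed. In particular, it may require the cycle to visit boundary vertices.

The proof uses just one property of cycles. If two pieces are cut out of a cycle, then the four loose ends can be paired in three ways, and an \emph{even} number of these give a single cycle again. We call a routing request with this parity property an \emph{even query}, and we preserve all even queries at once (Theorem~\ref{thm:even}). Asking for disjoint paths between two terminal sets is an even query too, which gives our second result.

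\begin{theorem}\label{thm:cuts}
\begin{enumerate}
\item[(i)] Given a graph $G$ and a set $W$ of $k$ vertices, one can compute in randomized polynomial time a topological minor $G'$ of $G$ that contains $W$ and has $\Oh(k^5)$ vertices and edges, such that for all $A_1,A_2\subseteq W$ the maximum number of vertex-disjoint $A_1$--$A_2$ paths is the same in $G$ and $G'$. The failure probability is at most $2^{-|V(G)|}$.
\item[(ii)] For every integer $r\ge1$, every graph of treewidth at least $4r$ has a topological minor with $\Oh(r^5)$ vertices and edges and treewidth at least $r$.
\end{enumerate}
\end{theorem}

The algorithm has three ingredients. First, we assign to every edge a vector of dimension $\binom k2$, namely the derivative of a compressed $k\times k$ matrix with respect to that edge. A linear dependence test on these vectors gives a safe rule for deleting edges. Once the rule no longer applies, \emph{any} further deletion lowers the rank of the vectors.

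Second, we show that in such a reduced graph only $\Oh(k^3)$ edges are indispensable for any one query, where a subdivided edge counts once. We do not bound the size of the reduced graph itself.

Third, we alternate between applying the rule and deleting a random edge. Because of the rank, there are only $\Oh(k^2)$ random deletions in total. So a fixed query is likely to survive if we stop at $\Theta(k^5)$ edges. A vote over many such runs then identifies an edge that no query needs.

\subparagraph{Related work.}
Kawarabayashi~\cite{Kaw08} gave a deterministic fixed-parameter algorithm for \SC, and Bj\"orklund, Husfeldt, and Taslaman~\cite{BHT12} a randomized one with running time $2^{|K|}n^{\Oh(1)}$. A recent dichotomy for the problem is due to Bentert, Cavallaro, and Wiederrecht~\cite{BCW26}. The planar kernel of~\cite{GRZ25} is deterministic and has near-linear size. Some freedom in pairing the terminals is necessary for results like ours, since \textsc{Disjoint Paths} has no polynomial kernel unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$~\cite{BTY11}.

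Kratsch and Wahlstr\"om~\cite{KW20} preserve all vertex cuts between $k$ terminals with $\Oh(k^3)$ vertices, and Koana and Kumabe~\cite{KK26} derandomized their cut-covering method. These sparsifiers arise by bypassing vertices and need not be minors of the input. Chekuri and Chuzhoy~\cite{CC15} showed that the routability of \emph{two} pairs of $k$-element sets is preserved by a topological minor on $\Oh(k^4)$ vertices, and asked for a bound for $h$ pairs. Theorem~\ref{thm:cuts}(i) gives $\Oh((hk)^5)$. They also found, in graphs of treewidth $k$, subcubic topological minors with $\Oh(k^4)$ vertices and treewidth $k/\log^{\Oh(1)}k$, and asked whether polynomial size is possible with only a constant factor lost in the treewidth. Theorem~\ref{thm:cuts}(ii) shows that it is. Unlike their result, it does not bound the degree.

Several of our tools have precursors. Cancellation in characteristic two and elimination of the non-terminal block of a Tutte-like matrix come from~\cite{BHT12,Wah13}. Lemma~\ref{lem:detect} is a version of Wahlstr\"om's encoding for arbitrary even queries, and is also related to Fomin's identity for walk matrices~\cite{Fom01}. Linear relations modulo two between pairings underlie the work of Cygan, Kratsch, and Nederlof~\cite{CKN18} on Hamiltonicity. Our vertex vectors are an analogue of the rubber band embeddings of Linial, Lov\'asz, and Wigderson~\cite{LLW88}. Finally, Lemma~\ref{lem:hop} adapts Woodall's hopping lemma, as used for cycles through prescribed edges by Woodall~\cite{Woo77} and by H\"aggkvist and Thomassen~\cite{HT82}. We prove all of these in the form that we need.

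\subparagraph{Organization.}
Section~\ref{sec:prelim} fixes the terminology. Section~\ref{sec:algebra} develops the algebraic reduction rule, and Section~\ref{sec:vital} bounds the indispensable part of a reduced graph. Section~\ref{sec:even} contains the algorithm for even queries. Theorems~\ref{thm:main} and~\ref{thm:cuts} are derived in Sections~\ref{sec:cycle} and~\ref{sec:cuts}, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subparagraph{Graphs and threads.}
All graphs are finite, simple, and undirected unless stated otherwise. For $X\subseteq V(G)$ we write $N(X)$ for the set of vertices outside $X$ that have a neighbor in $X$, we let $N[X]=X\cup N(X)$, and we let $E(X)$ be the set of edges with at least one end in $X$. The subpath of a path $P$ between $u$ and $v$ is $P[u,v]$. A \emph{topological minor} is obtained by deleting edges and vertices and suppressing vertices of degree two.

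Let $T\subseteq V(G)$ be a set of \emph{terminals}; the other vertices are \emph{inner}. Relate two edges if they share an inner vertex of degree two. The classes of the equivalence relation generated in this way are the \emph{threads} of $(G,T)$. Each thread is the edge set of a path or a cycle. To \emph{shorten} $(G,T)$ means to delete all isolated inner vertices and to suppress inner vertices of degree two in threads with more than three edges, as long as there are such threads. If there are $m$ threads, the result is a simple graph with at most $3m$ edges and at most $|T|+6m$ vertices.

\subparagraph{Kernelization and boundaried kernelization.}
A \emph{kernelization} maps an instance with parameter $k$, in polynomial time, to an equivalent instance of the same problem whose size is bounded by a function of $k$. It is \emph{polynomial} if this function is, and \emph{randomized} if equivalence may fail with a stated probability.

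We use boundaried kernelization as defined in~\cite{AK25b}, specialized to our problem. A boundaried instance $(G_B,K_G)$ consists of a graph $G$ and sets $B,K_G\subseteq V(G)$. If $V(G)\cap V(H)=B$, then $(G_B,K_G)\oplus(H_B,K_H)$ is the instance $(G\cup H,K_G\cup K_H)$. Two instances with boundary $B$ are \emph{gluing equivalent} if they give the same answer when glued to any $(H_B,K_H)$. A boundaried kernelization computes in polynomial time a gluing equivalent instance whose size is bounded in terms of $|B|+|K_G|$. For $B=\emptyset$ and empty $H$ we get an ordinary kernelization.

\subparagraph{Linkages and even queries.}
Let $U\subseteq T$ be nonempty and of even size. A \emph{pairing} of $U$ is a partition into two-element sets. A \emph{linkage on $U$} is a union of vertex-disjoint paths, each with at least one edge, whose ends are exactly the vertices of $U$ and whose internal vertices are inner. A linkage $\cL$ defines a pairing $\pi(\cL)$ of $U$.

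\begin{definition}[Even query]
A \emph{query} is a function $f$ from the pairings of such a set $U$ to $\F_2$. It is \emph{even} if for all distinct $a,b,c,d\in U$ and every pairing $\pi$ of $U\setminus\{a,b,c,d\}$,
\begin{equation}\label{eq:even}
f(\pi\cup\{ab,cd\})+f(\pi\cup\{ac,bd\})+f(\pi\cup\{ad,bc\})=0 .
\end{equation}
A \emph{solution} of $f$ in a graph is a linkage $\cL$ on $U$ with $f(\pi(\cL))=1$.
\end{definition}

A spanning subgraph $G'$ of $G$ is \emph{faithful} if every even query that has a solution in $G$ has one in $G'$. A reduction rule is \emph{safe} if it produces a faithful subgraph.

Suppose that $f$ has a solution in $G$. An edge or thread is \emph{vital} for $f$ if every solution contains it. A linkage that contains one edge of a thread contains the whole thread. Hence $f$ still has a solution after deleting a thread that is not vital.

\section{Algebraic tools for kernelization}\label{sec:algebra}

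In this and the next two sections, $G$ is a graph with vertex set $V$, $n=|V|$, and a set $T$ of $k\ge2$ terminals. We put $I=V\setminus T$ and $d=\binom k2$.

Let $\K$ be the field of rational functions over $\F_2$ with a variable $x_{uv}$ for each two-element set $uv\subseteq V$ and a variable $z_v$ for each $v\in I$. Let $A$ be the symmetric $V\times V$ matrix with $A_{uv}=x_{uv}$ for $uv\in E(G)$, with $A_{vv}=z_v$ for $v\in I$, and with all other entries zero. The determinant $D=\det A[I,I]$ contains the monomial $\prod_{v\in I}z_v$, so it is nonzero. Define
\[
M=A[T,T]+A[T,I]\,A[I,I]^{-1}A[I,T].
\]
Let $\bP$ be the $V\times T$ matrix whose block $\bP[T,T]$ is the identity and for which $\bP[I,T]=A[I,I]^{-1}A[I,T]$. As the characteristic is two, we have
\begin{equation}\label{eq:harmonic}
(A\bP)[I,T]=0\qquad\text{and}\qquad M=\bP^{\top}A\bP .
\end{equation}
Let $p_v\in\K^T$ be the row of $\bP$ indexed by $v$, written as a column vector. For any two vertices $u,v$, adjacent or not, define
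\[
\omega_{uv}=p_u\wedge p_v=\bigl(p_u(s)p_v(t)+p_u(t)p_v(s)\bigr)_{st\in\binom T2}\in\K^{d}.
\]
For $e\in E(G)$, the rows of $\partial\bP/\partial x_e$ indexed by $T$ are zero. So~\eqref{eq:harmonic} gives $\partial M/\partial x_e=\bP^\top(\partial A/\partial x_e)\bP$, and in particular
\begin{equation}\label{eq:derivative}
\partial M_{st}/\partial x_e=\omega_e(st)\qquad\text{for distinct }s,t\in T .
\end{equation}
Let $\rho(G)\le d$ be the rank of $\{\omega_e\mid e\in E(G)\}$ over $\K$.

We indicate the graph by a superscript when necessary. The denominators of all the above entries are powers of $D$, and $D$ stays nonzero when $x$-variables are set to zero. Hence the objects for a spanning subgraph $G'$ arise from those for $G$ by substituting $x_e=0$ for all deleted edges $e$. A determinant that vanishes before the substitution also vanishes afterwards. We will use repeatedly that, for this reason, \emph{the rank of a fixed family of vectors $p_v$ or $\omega_{uv}$ cannot increase when edges are deleted.}

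For a query $f$ on $U$ let
\[
\Phi_f(M)=\sum_{\pi}f(\pi)\prod_{st\in\pi}M_{st}\qquad\text{and}\qquad F^G=\Phi_f(M^G),
\]
where $\pi$ ranges over the pairings of $U$. Suppose that the components of $G$ that meet $U$ form a linkage $\cL$ on $U$. Then $M_{st}=0$ if $s,t\in U$ lie on different paths. For the two ends of a path $P$, Cramer's rule gives $M_{st}=\prod_{e\in E(P)}x_e/D_P$, where $D_P$ is the principal minor of $A$ on the internal vertices of $P$. In this case, therefore,
\begin{equation}\label{eq:linkage}
F^G=f(\pi(\cL))\cdot\frac{\prod_{e\in E(\cL)}x_e}{\prod_{P\in\cL}D_P}.
\end{equation}

\begin{lemma}\label{lem:detect}
An even query $f$ has a solution in $G$ if and only if $F^G\neq0$.
\end{lemma}
\begin{proof}
If $\cL$ is a solution, set $x_e=0$ for all $e\notin E(\cL)$. By~\eqref{eq:linkage} the result is nonzero, so $F^G\ne0$.

For the converse we first show that $DF^G$ is a polynomial. Let $U'\subseteq U$ have size $2i\geq4$, and let $\pi$ be a pairing of $U\setminus U'$. Then $\sum_{\pi'}f(\pi\cup\pi')=0$, where $\pi'$ ranges over the pairings of $U'$. For $i=2$ this is~\eqref{eq:even}. For larger $i$ it follows by induction after grouping the terms by the partner of one fixed element of $U'$. Now let $p\in\K^T$. The coefficient of $\mu^i$ in $\Phi_f(M+\mu pp^\top)$ is
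\[
\sum_{|U'|=2i}\ \prod_{u\in U'}p(u)\ \sum_{\pi}\ \prod_{st\in\pi}M_{st}\ \sum_{\pi'}f(\pi\cup\pi'),
\]
which vanishes for $i\ge2$. Thus $\Phi_f(M+\mu pp^\top)=\Phi_f(M)+\mu\, c(p)$ for some $c(p)\in\K$.

Fix $v\in I$, let $\gamma=(A[I,I]^{-1})_{vv}$, and replace $z_v$ by $z_v+\lambda$ for a new variable $\lambda$. Then $D$ becomes $(1+\lambda\gamma)D$. By the Sherman--Morrison formula, $M$ becomes $M+\frac{\lambda}{1+\lambda\gamma}p_vp_v^\top$. So $DF^G$ becomes
\[
D\cdot\bigl((1+\lambda\gamma)F^G+\lambda\, c(p_v)\bigr),
\]
a polynomial in $\lambda$. Hence the denominator of $DF^G$ in lowest terms does not involve $z_v$. This holds for all $v\in I$. The denominator also divides a power of $D$, so it divides every coefficient of that power, viewed as a polynomial in the $z$-variables. The leading coefficient is $1$. Thus $DF^G$ is a polynomial.

Now assume $F^G\neq0$. Multiply row $v$ and column $v$ of $A$ by $\lambda$; that is, replace each $x_{uv}$ by $\lambda x_{uv}$ and, if $v$ is inner, $z_v$ by $\lambda^2z_v$. If $v$ is inner, this fixes $M$ and multiplies $D$ by $\lambda^2$. If $v$ is a terminal, it fixes $D$ and multiplies row and column $v$ of $M$ by $\lambda$. So $DF^G$ is multiplied by $\lambda^2$ for $v\in I$, by $\lambda$ for $v\in U$, and by $1$ for $v\in T\setminus U$.

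Take any monomial of $DF^G$ and read it as a multigraph, with $z_v$ as a loop at $v$. By the previous paragraph, inner vertices have degree two, vertices of $U$ have degree one, and other terminals have degree zero. So the components that meet $U$ form a linkage $\cL$ on $U$ in $G$. Set all $x$-variables that are absent from the monomial to zero. Then $DF^G$ remains nonzero, and~\eqref{eq:linkage} gives $f(\pi(\cL))=1$.
\end{proof}

We can now state the first rule. Note that all vectors in it are computed \emph{after} removing the edge.

\begin{rrule}\label{rr:span}
If $e\in E(G)$ and $\omega_e^{G-e}$ lies in the span of $\{\omega_h^{G-e}\mid h\in E(G-e)\}$, then delete $e$.
\end{rrule}

\begin{lemma}\label{lem:safe}
Reduction Rule~\ref{rr:span} is safe.
\end{lemma}
\begin{proof}
Suppose that an even query $f$ has a solution $\cL$ in $G$ but none in $G-e$. Then $e\in E(\cL)$, and $F^{G-e}=0$ by Lemma~\ref{lem:detect}. Regard $\Phi_f$ as a polynomial in the $d$ off-diagonal entries of a symmetric matrix, and let $Y\in\K^d$ be its gradient at $M^{G-e}$. By the chain rule and~\eqref{eq:derivative},
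\[
\langle Y,\omega_h^{G-e}\rangle=\frac{\partial F^{G-e}}{\partial x_h}=0\quad\text{for }h\in E(G-e),
\qquad
\langle Y,\omega_e^{G-e}\rangle=\frac{\partial F^{G}}{\partial x_e}\Big|_{x_e=0}.
\]
By the condition of the rule, the last expression is zero too. Now set all $x$-variables outside $E(\cL)$ to zero in it. By~\eqref{eq:linkage} we obtain $\prod_{h\in E(\cL)\setminus\{e\}}x_h$ divided by $\prod_{P\in\cL}D_P|_{x_e=0}$. This is nonzero, a contradiction.
\end{proof}

We call $G$ \emph{reduced} if Reduction Rule~\ref{rr:span} does not apply to it.

\begin{lemma}\label{lem:reduced}
If $G$ is reduced, then no inner vertex has degree one, and $\rho(G')<\rho(G)$ for every proper spanning subgraph $G'$ of $G$.
\end{lemma}
\begin{proof}
If $e$ is the only edge at an inner vertex $u$, then $p_u^{G-e}=0$. So $\omega_e^{G-e}=0$ and the rule applies. For the second statement let $e\in E(G)\setminus E(G')$. As the rule does not apply to $e$, the family $\{\omega_h^{G-e}\mid h\in E(G)\}$ has rank $\rho(G-e)+1$. Hence $\rho(G)\ge\rho(G-e)+1\ge\rho(G')+1$.
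\end{proof}

\section{Vital threads in reduced graphs}\label{sec:vital}

The goal of this section is the following bound.

\begin{lemma}\label{lem:vital}
Let $G$ be reduced and let $f$ be an even query with a solution in $G$. Then at most $k(d+1)/2$ threads are vital for $f$.
\end{lemma}

We follow one path of a solution. For each vital edge on it, we enclose the part of the path before that edge in a set whose neighborhood is linked to the terminals. In a reduced graph, an unused edge outside such a set contributes a new dimension, and this can happen only $d$ times.

\begin{definition}[Tight set]
Let $\cL$ be a linkage in $G$. A set $X\subseteq I$ is \emph{$\cL$-tight} if there are vertex-disjoint paths $R_y$, for $y\in N(X)$, such that $R_y$ leads from $y$ to a terminal, contains no other terminal, and uses only edges of $\cL$. If $y$ is a terminal, then $R_y$ consists of $y$ alone.
\end{definition}

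\begin{lemma}\label{lem:tight}
Let $G$ be reduced, let $X$ be $\cL$-tight, and let $e\in E(G)\setminus(E(X)\cup E(\cL))$. Then $\omega^G_e$ is not in the span of $\{\omega^G_h\mid h\in E(X)\}$.
\end{lemma}
\begin{proof}
In the spanning subgraph that has only the edges of the paths $R_y$, each $p_y$ is a nonzero multiple of the unit vector of the terminal on $R_y$. These terminals are distinct. Hence the vectors $p_y$, for $y\in N(X)$, are linearly independent in this subgraph, and therefore also in $G-e$ and in $G$.

By~\eqref{eq:harmonic} we have $\bP[X,T]=A[X,X]^{-1}A[X,N(X)]\,\bP[N(X),T]$. The blocks of $A$ in this formula are the same for $G$ and $G-e$. So there are vectors $q_v\in\K^{N(X)}$, for $v\in N[X]$, such that $p_v=\sum_{y\in N(X)}q_v(y)p_y$ holds in both graphs. In either graph the linear map $q\mapsto\sum_yq(y)p_y$ is injective, and hence so is its exterior square. Thus $\{\omega_h\mid h\in E(X)\}$ has the same rank $r$ in $G$ and in $G-e$, namely the rank of $\{q_u\wedge q_v\mid uv\in E(X)\}$.

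If the lemma fails, then $\{\omega_h\mid h\in E(X)\cup\{e\}\}$ has rank $r$ in $G$, and hence rank at most $r$ in $G-e$. Then $\omega_e^{G-e}$ is spanned by $\{\omega_h^{G-e}\mid h\in E(X)\}$, and Reduction Rule~\ref{rr:span} applies to $e$, a contradiction.
\end{proof}

The next lemma supplies the tight sets. It is purely combinatorial and does not need $G$ to be reduced.

\begin{lemma}\label{lem:hop}
Let $\cL$ be a solution of an even query $f$, and let $P$ be a path of $\cL$ with ends $s$ and $t$. Let $g=ab$ be a vital edge on $P$, where $a$ is closer to $s$ than $b$. Then there is an $\cL$-tight set $X$ such that $X\cap V(P)=V(P[s,a])\setminus\{s\}$ and no edge other than $g$ joins $X$ to $P[b,t]$.
\end{lemma}
\begin{proof}
Until the last paragraph of the proof, neighbors are taken in $G-g$. Let $X_0=V(P[s,a])\setminus\{s\}$. Obtain $X_j$ from $X_{j-1}$ by adding
\begin{itemize}
\item every inner vertex of $N(X_{j-1})$ that does not lie on $\cL$, and
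\item for every path $Q\ne P$ of $\cL$, every vertex that lies on $Q$ strictly between two vertices of $N[X_{j-1}]$.
\end{itemize}
Let $X=\bigcup_jX_j$. Then $X\subseteq I$ and $X\cap V(P)=X_0$.

Consider a solution $\cM$ of $f$ in the \emph{complete} graph on $V$, and let $sy$ be its edge at $s$. We call $\cM$ a \emph{configuration of level $j$} if
\begin{enumerate}
\item[(a)] all edges of $\cM$ other than $sy$ belong to $G-g$;
\item[(b)] every vertex of $X_j$ is incident with the same edges in $\cM$ as in $\cL-P$; and
\item[(c)] $y$ has a neighbor in $X_j$.
\end{enumerate}
Condition (b) implies $y\notin X_j$, since $\cL-P$ has no edge at $s$.

We claim that no configuration exists. Otherwise, choose one whose level $j$ is minimum, and let $q\in X_j$ be a neighbor of $y$. If $j=0$, then $\cM$ avoids $X_0$ by (b). Replacing $sy$ by $P[s,q]$ followed by $qy$ then gives a solution in $G-g$, although $g$ is vital. So $j\geq1$. By minimality, $y$ has no neighbor in $X_{j-1}$, and thus $q\in X_j\setminus X_{j-1}$.

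\emph{Case 1: $q$ does not lie on $\cL$.} Then $q$ has a neighbor in $X_{j-1}$, and $\cM$ avoids $q$ by (b). Replace $sy$ by the two edges $sq$ and $qy$. This keeps the pairing and changes no edge at $X_{j-1}$. We get a configuration of level $j-1$, a contradiction.

\emph{Case 2: $q$ is an internal vertex of a path $Q\ne P$ of $\cL$.} Let $Q_1$ and $Q_2$ be the two components of $Q-q$. For $\alpha\in\{1,2\}$ let $i_\alpha$ be the least index such that $N[X_{i_\alpha}]$ meets $Q_\alpha$, and choose a vertex $q_\alpha$ in this intersection. As $q$ was added in round $j$, we have $i_\alpha\le j-1$.

A vertex of $Q$ that is added in a round $i\le i_\alpha$ lies strictly between two vertices of $N[X_{i-1}]$. Neither of these is on $Q_\alpha$, so the added vertex is on $Q_{3-\alpha}$. Therefore
\begin{equation}\label{eq:untouched}
X_{i_\alpha}\cap\bigl(V(Q_\alpha)\cup\{q\}\bigr)=\emptyset .
\end{equation}
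In particular, $q_\alpha$ has a neighbor in $X_{i_\alpha}\subseteq X_{j-1}$, and so $q_\alpha\ne y$. Moreover, all internal vertices of $Q[q_1,q_2]$ belong to $X_j$, and $q$ is one of them. By (b), $Q[q_1,q_2]$ is therefore a subpath of a path of $\cM$. It contains neither $s$ nor $y$.

Obtain $\cM_\alpha$ from $\cM$ as follows: remove $sy$, remove the edges and internal vertices of $Q[q_\alpha,q]$, and add the edges $sq_\alpha$ and $yq$. By~\eqref{eq:untouched}, no edge at $X_{i_\alpha}$ is affected. Hence, if $\cM_\alpha$ is a solution of $f$ in the complete graph, then it is a configuration of level $i_\alpha<j$. We show that this happens for some $\alpha$.

Suppose first that $Q[q_1,q_2]$ lies on the path of $\cM$ that starts at $s$. By symmetry, this path visits $s,y,q_1,q,q_2$ in this order. In $\cM_1$ it is replaced by a path that goes from $s$ to $q_1$, runs backwards to $y$, moves to $q$, and continues as before. So $\cM_1$ is a linkage with the same pairing as $\cM$.

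Suppose now that $Q[q_1,q_2]$ lies on another path of $\cM$, whose end on the side of $q_\alpha$ is $c_\alpha$. Let $t'$ be the partner of $s$ in $\cM$. Then $\cM_1$ and $\cM_2$ are both linkages. The pairings of $\cM$, $\cM_1$, and $\cM_2$ contain
\[
\{st',c_1c_2\},\qquad\{sc_1,t'c_2\},\qquad\{sc_2,t'c_1\},
\]
respectively, and agree otherwise. Since $f(\pi(\cM))=1$, equation~\eqref{eq:even} shows that $\cM_1$ or $\cM_2$ is a solution. This contradiction proves the claim.

If a vertex $y$ of $P[b,t]$ had a neighbor in some $X_j$, then replacing $P[s,y]$ in $\cL$ by the edge $sy$ would give a configuration of level $j$. So no edge of $G$ other than $g$ joins $X$ to $P[b,t]$.

It remains to check tightness, with neighborhoods now taken in $G$. On $P$, only $s$ and $b$ can belong to $N(X)$. We use the trivial path for $s$ and the path $P[b,t]$ for $b$. On any other path $Q$ of $\cL$, all vertices strictly between the first and the last vertex of $N[X]$ belong to $X$. Hence $Q$ contains at most two vertices of $N(X)$, and these can be joined to ends of $Q$ by disjoint subpaths that contain one terminal each. All remaining vertices of $N(X)$ are terminals outside $\cL$, and for them we use trivial paths.
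\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:vital}]
Fix a solution $\cL$. It has at most $k/2$ paths, and every vital thread is a subpath of one of them. So it suffices to show that a path $P$ of $\cL$, say from $s$ to $t$, contains at most $d+1$ vital threads.

Disregard the thread that contains the last edge of $P$. Let $g_1,\dots,g_r$ be the last edges of the other vital threads on $P$, in order from $s$ to $t$, and write $g_i=a_ib_i$ with $a_i$ closer to $s$. The vertex $b_i$ is inner, it is internal on $P$, and a thread ends there. So it has degree at least three and is incident with an edge $e_i\notin E(\cL)$.

Let $X$ be the set given by Lemma~\ref{lem:hop} for $g_i$. It contains $b_1,\dots,b_{i-1}$, so $e_1,\dots,e_{i-1}\in E(X)$. On the other hand $e_i\notin E(X)$, because $b_i\notin X$ and only $g_i$ can join $b_i$ to $X$. By Lemma~\ref{lem:tight}, the vector $\omega_{e_i}$ is not spanned by $\omega_{e_1},\dots,\omega_{e_{i-1}}$. As this holds for every $i$, we get $r\le\rho(G)\le d$.
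\end{proof}

\section{Preserving all even queries}\label{sec:even}

We now combine the rank bound with Lemma~\ref{lem:vital}. We first give a procedure that preserves any one query with constant probability, without knowing the query. We then use it to find threads that can be deleted for all queries.

\begin{theorem}\label{thm:even}
There is a randomized polynomial-time algorithm that, given an $n$-vertex graph $G$ with $k\ge2$ terminals, returns a spanning subgraph with $\Oh(k^5)$ threads that is faithful with probability at least $1-2^{-n}$.
\end{theorem}

For the moment we assume that the condition of Reduction Rule~\ref{rr:span} can be tested without error. Let $m^*=4kd(d+1)=\Oh(k^5)$. The procedure $\Thin(G)$ works on a copy of $G$ as follows.
\begin{enumerate}
\item Apply Reduction Rule~\ref{rr:span} exhaustively.
\item If the current graph has at most $m^*$ threads, return it.
\item Otherwise, delete the edges of a uniformly random thread of the current graph and go to Step~1.
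\end{enumerate}

\begin{lemma}\label{lem:thin}
If an even query $f$ has a solution in $G$, then it has a solution in $\Thin(G)$ with probability at least $7/8$.
\end{lemma}
\begin{proof}
Step~1 does not increase $\rho$. Step~3 is applied to a reduced graph, so it decreases $\rho$ by Lemma~\ref{lem:reduced}. Hence Step~3 is executed at most $d$ times.

By Lemma~\ref{lem:safe}, only Step~3 can destroy the last solution of $f$, and it does so only by choosing a vital thread. Condition on any history in which $f$ still has a solution when Step~3 is reached. By Lemma~\ref{lem:vital}, a vital thread is chosen with probability at most $k(d+1)/(2m^*)=1/(8d)$. A union bound over the at most $d$ executions completes the proof.
\end{proof}

We say that a thread of $G$ \emph{survives} a run of $\Thin(G)$ if all its edges are in the returned graph.

\begin{lemma}\label{lem:survive}
If $G$ is reduced and has $m>12m^*$ threads, then at most $3m/4$ of them survive any run of $\Thin(G)$.
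\end{lemma}
\begin{proof}
Let $Z$ be the set of inner vertices of degree at least three in $G$. Each thread contributes at most two to the sum of their degrees, so $|Z|\le 2m/3$.

The returned graph $G'$ is reduced, so it has no inner vertex of degree one. Hence its edge set is the union of the surviving threads. The threads of $G'$ arise from the surviving threads by merging at the vertices of $Z$ that have degree two in $G'$. Each such vertex lowers the number of threads by at most one. As $G'$ has at most $m^*$ threads, at most $m^*+|Z|\le m/12+2m/3=3m/4$ threads survive.
\end{proof}

\begin{rrule}\label{rr:vote}
Suppose that $G$ is reduced and has more than $12m^*$ threads. Perform $R=200n$ independent runs of $\Thin(G)$. Delete from $G$ the edges of one thread that survives the fewest runs.
\end{rrule}

\begin{lemma}\label{lem:vote}
An application of Reduction Rule~\ref{rr:vote} is safe with probability at least $1-n^2e^{-R/32}$.
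\end{lemma}
\begin{proof}
Call a thread \emph{essential} if it is vital for some even query. Deleting a thread that is not essential gives a faithful subgraph.

Let $S$ be an essential thread, and fix a query $f$ for which it is vital. Whenever $\Thin(G)$ contains a solution of $f$, the thread $S$ survives. By Lemma~\ref{lem:thin} this happens with probability at least $7/8$ in each run. By Hoeffding's inequality, the probability that $S$ survives at most $3R/4$ runs is at most $e^{-2R/8^2}=e^{-R/32}$. There are at most $n^2$ threads. So with the stated probability, every essential thread survives more than $3R/4$ runs. By Lemma~\ref{lem:survive} and averaging, the deleted thread survives at most $3R/4$ runs, and hence it is not essential.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
Apply Reduction Rule~\ref{rr:span} exhaustively. If at most $12m^*$ threads remain, stop. Otherwise apply Reduction Rule~\ref{rr:vote} once and repeat. Every application deletes an edge, so Reduction Rule~\ref{rr:vote} is used at most $n^2$ times. With exact tests, Lemmas~\ref{lem:safe} and~\ref{lem:vote} show that the result is faithful except with probability $n^4e^{-200n/32}\le2^{-n-1}$.

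It remains to implement the test of Reduction Rule~\ref{rr:span}, which compares the ranks of two families of vectors $\omega_h^{G-e}$. After multiplication by $(D^{G-e})^2$, their entries are polynomials of degree at most $2n$. Substitute independent uniform elements of $\F_{2^\ell}$ for the variables, and compute the vectors and both ranks by Gaussian elimination. (If $A[I,I]$ becomes singular, answer arbitrarily.) The answer is correct if $D^{G-e}$ and one largest nonzero minor of each family stay nonzero. By the Schwartz--Zippel lemma, this fails with probability at most $(n+4nd)/2^\ell$.

Whatever the answers are, every round of the algorithm and of $\Thin$ deletes an edge or stops. So the total number of tests is bounded by a fixed polynomial in $n$, and the output always has at most $12m^*$ threads. For a suitable $\ell=\Oh(n)$, all tests are correct with probability at least $1-2^{-n-1}$.
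\end{proof}

\section{Steiner Cycle[$|K|$]}\label{sec:cycle}

A cycle of a glued graph meets the local graph in a system of paths. We split each relevant vertex into two twins, as in~\cite{Wah13}, so that these paths form a linkage. The rest of the cycle then defines the following query.

\begin{lemma}\label{lem:cyclequery}
Let $\sigma$ be a pairing of $U$. Let $f_\sigma(\pi)=1$ if the multigraph on $U$ with edges $\sigma$ and $\pi$ is connected, and $f_\sigma(\pi)=0$ otherwise. Then $f_\sigma$ is even.
\end{lemma}
\begin{proof}
Let $\pi$ be a pairing of $U\setminus\{a,b,c,d\}$. The edges of $\sigma$ and $\pi$ form two paths, whose ends are $a,b,c,d$, and possibly some cycles. If there is a cycle, then all three terms of~\eqref{eq:even} are zero. Otherwise, one pairing of $\{a,b,c,d\}$ closes each path separately, and the other two produce a single cycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
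Let $(G_B,K_G)$ be the input. We extend $B\cup K_G$ to a set $W$ as follows. For each vertex of $B\cup K_G$ that lies on a cycle of $G$, add a second vertex of one such cycle. If $G$ has any cycle, also add two vertices of some cycle. Then $|W|\le2|B\cup K_G|+2$. If $W=\emptyset$, then $G$ is a forest without boundary or specified vertices, and we output the empty graph.

Otherwise, construct $\hat G$ from $G-W$ by adding, for each $w\in W$, two terminals $w^1$ and $w^2$ that are both adjacent to all neighbors of $w$ in $G-W$. Apply Theorem~\ref{thm:even} to $\hat G$ and obtain $\hat G'$. Let $G'$ arise from $\hat G'$ by identifying $w^1$ and $w^2$ into $w$ for each $w\in W$, merging parallel edges, and adding all edges of $G[W]$. Then $G'$ is a spanning subgraph of $G$.

If two edges share an inner vertex of degree two in $\hat G'$, then their images in $G'$ coincide or again share a vertex of degree two outside $W$. So each thread of $\hat G'$ is mapped into one thread of $(G',W)$. Together with the edges of $G[W]$, this gives $\Oh(|W|^5)$ threads. We shorten $(G',W)$ and output the result, together with $B$ and $K_G$. It is a topological minor of $G$ of the claimed size. Shortening removes only isolated and degree-two vertices outside $B\cup K_G$, so it does not change the answer of any glued instance. It remains to compare $G'$ with $G$.

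Fix $(H_B,K_H)$ and put $K=K_G\cup K_H$. Every cycle of $G'\cup H$ is a cycle of $G\cup H$, so there are no false positives. For the other direction, assume that $\hat G'$ is faithful. This event does not depend on $(H_B,K_H)$ and has probability at least $1-2^{-|V(G)|}$. Let $C$ be a cycle of $G\cup H$ through $K$.

Suppose that $C$ meets $V(G)\setminus W$ and has at most one vertex in $W$. Then $C-W$ is connected. Since $B\subseteq W$, it follows that $C$ lies in $G$. Hence $K\subseteq B\cup K_G\subseteq W$ and $|K|\le1$. By the choice of $W$, we can replace $C$ by a cycle of $G$ through $K$ that has at least two vertices in $W$. If $C$ avoids $V(G)\setminus W$, then it is a cycle of $G'\cup H$ and we are done. So we may assume that $C$ meets $V(G)\setminus W$ and has at least two vertices in $W$.

Extend each maximal subpath of $C$ in $G-W$ by its two neighbors on $C$. This gives paths $R_1,\dots,R_j$ of $G$, in cyclic order, each with two distinct ends in $W$. Let $S_i$ be the subpath of $C$ from the end of $R_i$ to the start of $R_{i+1}$, with indices modulo $j$; it may be a single vertex. The paths $S_i$ are pairwise disjoint, they lie in $G[W]\cup H$, and together they contain $K$.

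Each $w\in W$ is an end of at most two of the paths $R_i$. By assigning different twins to these ends, we turn $R_1,\dots,R_j$ into a linkage in $\hat G$ on a set $U$ of $2j$ terminals. Let $\sigma$ pair, for each $i$, the two elements of $U$ that are joined by $S_i$. Since $C$ is a single cycle, our linkage is a solution of $f_\sigma$. By Lemma~\ref{lem:cyclequery} and faithfulness, $f_\sigma$ has a solution $\cL'$ in $\hat G'$.

Every path of $\cL'$ has an internal vertex, because the terminals of $\hat G$ are independent. No path of $\cL'$ joins two twins: if $w^1,w^2\in U$, then $w^1w^2\in\sigma$ and $j\ge2$, so such a path would contradict $f_\sigma(\pi(\cL'))=1$. Thus $\cL'$ yields paths of $G'$ whose interiors are nonempty, disjoint, and contained in $V(G)\setminus W$. Their union with $S_1,\dots,S_j$ is $2$-regular, and it is connected because $f_\sigma(\pi(\cL'))=1$. It is therefore a cycle of $G'\cup H$ through $K$.
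\end{proof}

\section{Vertex cuts and treewidth}\label{sec:cuts}

For the statement on treewidth we need one known result. A set $W\subseteq V(G)$ is \emph{$r$-connected} if $|W|\ge r$ and any two sets $A_1,A_2\subseteq W$ with $|A_1|=|A_2|\le r$ are joined by $|A_1|$ vertex-disjoint paths in $G$. Paths of length zero are allowed.

\begin{lemma}[Diestel, Jensen, Gorbunov, and Thomassen~\cite{DJGT99}]\label{lem:djgt}
Let $r\ge1$. A graph of treewidth at least $4r$ contains an $(r+1)$-connected set of size at least $3r$. A graph that contains such a set has treewidth at least $r$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
For (i), obtain $\hat G$ from $G$ by attaching two new vertices $w^1,w^2$ of degree one to each $w\in W$. Only the new vertices are terminals. Let $A_1,A_2\subseteq W$ be nonempty and of equal size. Put $U_\alpha=\{w^\alpha\mid w\in A_\alpha\}$ and $U=U_1\cup U_2$. Let $f(\pi)=1$ exactly if every pair of $\pi$ joins $U_1$ to $U_2$.

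This query is even. Indeed, if some term of~\eqref{eq:even} is nonzero, then all pairs of $\pi$ join $U_1$ to $U_2$, and $\{a,b,c,d\}$ has two elements in each of these sets. Then exactly two terms are nonzero. The solutions of $f$ correspond to the systems of $|A_1|$ vertex-disjoint $A_1$--$A_2$ paths in $G$.

Apply Theorem~\ref{thm:even} to $\hat G$. In the result, declare the vertices of $W$ to be terminals, which creates at most $k$ additional threads. Then delete the vertices $w^1,w^2$ and shorten the graph. We obtain a topological minor $G'$ of $G$ of size $\Oh(k^5)$. If the subgraph from Theorem~\ref{thm:even} is faithful, then two subsets of $W$ of equal size $i$ are joined by $i$ disjoint paths in $G'$ if and only if they are in $G$. For arbitrary $A_1,A_2\subseteq W$, apply this to the sets of ends of a maximum system of disjoint $A_1$--$A_2$ paths.

For (ii), use Lemma~\ref{lem:djgt} to choose an $(r+1)$-connected set, and let $W$ be a subset of size exactly $3r$. It is $(r+1)$-connected as well. By (i), it remains so in some topological minor with $\Oh(r^5)$ vertices and edges. By Lemma~\ref{lem:djgt}, this minor has treewidth at least $r$.
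\end{proof}

\section{Conclusion}\label{sec:conclusion}

We have shown that \SC{} admits a randomized polynomial kernel, and even a boundaried one, that only deletes edges, removes isolated vertices, and suppresses vertices of degree two. So the problem does not separate randomized polynomial compression from randomized polynomial kernelization. The algebra behind the earlier compression is still present, but it now serves only to select the edges to delete.

Three questions remain. First, we do not know the right exponent. Compressions of size $\Oh(|K|^{2-\varepsilon})$ are excluded already for \textsc{Hamiltonian Cycle} unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$~\cite{JP17}. It is conceivable that Reduction Rule~\ref{rr:span} alone leaves only $\Oh(k^2)$ threads, but we have no polynomial bound for it. Second, our algorithm uses randomness both for rank computations and for sampling, and we do not know how to remove either use. Third, Wahlstr\"om's questions on compressing shortest cycles through $K$ and cycles of prescribed parity~\cite{Wah13} are not answered here, since our rules preserve neither length nor parity.

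\end{document}
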